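\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\es}{\varnothing}

\begin{document}

\title[Commutators on $C(K)$]
{An operator on a separable $C(K)$ space is a commutator if and only if it is not
a non-zero scalar modulo the largest ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an infinite compact metric space. We prove that an operator on $C(K)$
is a commutator if and only if it is not of the form $\lambda I+S$, where
$\lambda\ne0$ and $S$ fixes no copy of $C(K)$. For $K=[0,1]$ this solves a problem
left open by Apostol in 1973, and it confirms the conjecture of Dosev and Johnson
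for all separable $C(K)$ spaces. The method also determines the commutators on
$\ell_p(C(K))$ and on $L_1(L_q)$. On each of these spaces, countably many operators
from the largest ideal can be written as commutators with a common factor.
\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces in this paper are complex, and $\cB(X)$ stands for the algebra of
(bounded linear) operators on $X$. A commutator is an operator $[A,B]=AB-BA$ with
$A,B\in\cB(X)$. For $1\le p\le\infty$ we write $(\sum X)_p$ for the $\ell_p$-sum of
copies of $X$ indexed by $0,1,2,\dots$, and the value $p=0$ refers to the $c_0$-sum.
On such a sum, $P_n$ is the projection that replaces the coordinates
$0,\dots,n-1$ by zeros. The space $X$ has a \emph{Pe{\l}czy\'nski decomposition}
if it is isomorphic to $(\sum X)_p$ for one of these values of $p$. Put
$$\cM_X=\{T\in\cB(X): UTV\ne I \text{ for all } U,V\in\cB(X)\}.$$
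This set is norm closed, is stable under multiplication on either side, and
contains every proper ideal. So it is the largest proper ideal of $\cB(X)$ as soon
as it is closed under addition.

The identity of a unital Banach algebra is never a commutator, by the theorem of
Wintner and Wielandt \cite{Wi47,Wi49}. Passing to a quotient, one obtains the basic
necessary condition.

\begin{proposition}\label{necessary}
If $S$ lies in a proper ideal of $\cB(X)$ and $\lambda\ne0$, then $\lambda I+S$
is not a commutator.
\end{proposition}

In 1965, Brown and Pearcy \cite{BP65} showed that all other operators on $\ell_2$
are commutators. Apostol \cite{Ap72,Ap73} did the same for $\ell_p$
($1<p<\infty$) and $c_0$, and obtained partial results for $\ell_1$, $\ell_\infty$
and $C[0,1]$; see the account in \cite{DJS13}. The first two of these three spaces
were settled by Dosev \cite{Do09} and by Dosev and Johnson \cite{DJ10}. In
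\cite{DJ10} it was conjectured that Proposition \ref{necessary} describes all
non-commutators whenever $X$ has a Pe{\l}czy\'nski decomposition and $\cB(X)$ has a
largest ideal. For $1\le p,q<\infty$, this has been confirmed for $L_p$
\cite{DJS13}, for $(\sum\ell_q)_p$ \cite{CJZ11,Zh14}, and for the Schatten
$p$-classes, the trace class being treated recently by Huang, Sukochev and Yu
\cite{HSY26}. A principal tool has been the following sufficient condition from
\cite{DJ10} (see \cite[Theorem 1.1]{DJS13}).

\begin{theorem}\label{sufficient}
Let $X$ have a Pe{\l}czy\'nski decomposition, and let $T\in\cB(X)$ be bounded below
on a subspace $Z$ isomorphic to $X$. If $Z+T(Z)$ is complemented and the unit sphere
of $Z$ has positive distance from $T(Z)$, then $T$ is a commutator.
\end{theorem}

Members of the largest ideal need a separate argument, which usually starts from a
complemented copy of $X$ on which the operator has small norm.

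To our knowledge, the third of Apostol's spaces has remained open, as has every
infinite-dimensional separable $C(K)$ space not isomorphic to $c_0$. Our main
result, Theorem \ref{main}, classifies the commutators on all of them.

The plan of the proof comes from the work of Drnov\v{s}ek, M\"uller and Novak
\cite{DMN06} on products of two quasi-nilpotent operators on Hilbert space. They
shrink subspaces repeatedly until the operator is supported by one row and one
column of an operator matrix. They then cut the remaining space into an infinite sum
along which certain entries decay geometrically, and absorb these entries into
weighted shifts. The use of a zero corner to produce commutators on Hilbert space
is due to Anderson and Stampfli \cite{AS71}. In our setting shrinking only makes a
corner small, and so we repeat it infinitely often.

In Section 2 we show that operators with small corners are commutators. In
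Section 3 we find such corners on $C(K)$ and prove the main result. Section 4
deals with a common factor for a sequence of commutators.

\section{Operators with small corners}

By a \emph{corner} of $T\in\cB(X)$ we mean an operator $QTJ$, where $J:Y\to X$ and
$Q:X\to Y$ satisfy $QJ=I$. We first look at the commutators formed with one
particular weighted shift.

\begin{lemma}\label{shift}
Let $Y=(\sum X)_p$, where $1\le p\le\infty$ or $p=0$. Put $w_n=(n+1)^{-2}$, and
define $A\in\cB(Y)$ by
$$(Ax)_0=0,\qquad (Ax)_{n+1}=\frac{w_{n+1}}{w_n}\,x_n\quad(n\ge0).$$
If $T\in\cB(Y)$ and $\sum_n (n+1)^2\|P_nTP_n\|<\infty$, then $T=[A,B]$ for some
$B\in\cB(Y)$.
\end{lemma}

\begin{proof}
Define $L\in\cB(Y)$ by $(Lx)_n=(w_n/w_{n+1})x_{n+1}$. Then $LA=I$, $AL=P_1$,
$\|A\|\le1$, and
$$(L^jx)_n=\frac{w_n}{w_{n+j}}\,x_{n+j},\qquad \|L^j\|\le(j+1)^2 .$$
As $L^nTA^n=L^nP_nTP_nA^n$, the series $S=\sum_{n\ge0}L^nTA^n$ converges in norm.
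We have
$$T=S-LSA=[A,LS]+(I-P_1)S .$$
It remains to treat the operator $(I-P_1)S$, which has a single row. Let
$Z:Y\to X$ be given by $Zx=(Sx)_0$, and put
$$(Rx)_k=-w_k\,ZL^{k+1}x\qquad(x\in Y,\ k\ge0).$$
From the inequality
$$\frac{w_kw_n}{w_{n+k+1}}=\Bigl(\frac1{k+1}+\frac1{n+1}\Bigr)^2\le2w_k+2w_n$$
we obtain
$$\|(Rx)_k\|\le2\|Z\|\Bigl(w_k\|x\|+\sum_{n\ge0}w_n\|x_{n+k+1}\|\Bigr).$$
As a sequence in $k$, the first term in the brackets is summable. The second is an
absolutely convergent combination of translates of the sequence $(\|x_k\|)_k$.
Hence $Rx\in Y$ and $\|R\|\le4\|Z\|\sum_nw_n$.

Now $(RAx)_k=-w_kZL^kx$ for all $k\ge0$, whereas $(ARx)_k=-w_kZL^kx$ for $k\ge1$
and $(ARx)_0=0$. Thus $[A,R]x=(Zx,0,0,\dots)=(I-P_1)Sx$, and we may take $B=LS+R$.
\end{proof}

Series of this kind, formed with unweighted shifts, are classical in the subject,
and criteria related to the next one appear in \cite{Ap72,Ap73,Do09,DJ10}. For
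$p\in\{0,1,\infty\}$ an unweighted shift would suffice. The weights allow us to
dispense, for every $p$, with any smallness of the rows or columns of $T$.

\begin{theorem}\label{corner}
Suppose that $X$ is isomorphic to $Y=(\sum X)_p$, where $1\le p\le\infty$ or $p=0$.
If $T\in\cB(X)$ has a corner $QTJ\in\cB(Y)$ with $\|P_nQTJP_n\|\to0$, then $T$ is a
commutator.
\end{theorem}

\begin{proof}
Choose $k_1<k_2<\cdots$, omitting infinitely many positive integers, so that
$\|P_{k_n}QTJP_{k_n}\|\le4^{-n}$. Write $Y=Y'\oplus Y''$, where $Y'$ consists of the
sequences supported by $\{k_1,k_2,\dots\}$ and $Y''$ of those vanishing on this set.
Then $X=X_0\oplus J(Y')$ with $X_0=\ker Q\oplus J(Y'')$. Since $Y''$ is isometric to
$Y$, the space $X_0$ is isomorphic to $\ker Q\oplus J(Y)=X$.

Take an isomorphism $U$ of $X$ onto $X_0$, and define an isomorphism $W$ of $Y$ onto
$X$ by $Wx=Ux_0+Jx'$, where $x'\in Y'$ has $x_n$ in the place $k_n$ for $n\ge1$. For
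$v\in X$ and $n\ge1$ we have $(W^{-1}v)_n=(Qv)_{k_n}$. Consequently
$$\|P_nW^{-1}TWP_n\|\le\|P_{k_n}QTJP_{k_n}\|\le4^{-n}\qquad(n\ge1).$$
By Lemma \ref{shift} the operator $W^{-1}TW$ is a commutator, and hence so is $T$.
\end{proof}

In particular, $T$ is a commutator if the zero operator on $X$ is one of its
corners. This takes care of all operators that are not scalar modulo $\cM_X$, with
no information on the subspaces of $X$ and without Theorem \ref{sufficient}.

\begin{corollary}\label{large}
Suppose that $X$ has a Pe{\l}czy\'nski decomposition and that $\cM_X$ is an ideal.
Then every operator $T\notin\mathbb CI+\cM_X$ is a commutator.
\end{corollary}

\begin{proof}
The Banach algebra $\cB(X)/\cM_X$ is simple, so its non-zero central elements are
invertible. As spectra are non-empty, its centre consists of the scalars. Thus the
class of $T$ is not central.

Since $X$ is isomorphic to $X\oplus X$, the algebra $\cB(X)$ is generated by
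idempotents. Indeed, a strictly triangular $2\times2$ operator matrix is a difference
of two idempotents, and such matrices generate all others. Hence there is an
idempotent $P$ with
$$PT(I-P)-(I-P)TP=[P,T]\notin\cM_X .$$
Replacing $P$ by $I-P$ if necessary, we find $U$ and $V$ with $UPT(I-P)V=I$. The
operators $Q=UP$ and $R=(I-P)V$ satisfy $QR=0$ and $QTR=I$. For $J=TR-RQT^2R$ we
get $QJ=I$ and $QTJ=0$, so Theorem \ref{corner} applies.
\end{proof}

Let us say that $X$ has \emph{almost scalar corners} if for every $T\in\cB(X)$ and
$\e>0$ there are $Q,J\in\cB(X)$ and $\lambda\in\mathbb C$ such that
$$QJ=I,\qquad \|Q\|,\|J\|\le1+\e,\qquad \|QTJ-\lambda I\|<\e .$$
Such reductions to a scalar are used to prove that a space is primary; compare the
projectional factors of \cite{LMMS22}.

\begin{theorem}\label{general}
Let $X$ be a separable Banach space isometric to $(\sum X)_p$, where
$1\le p<\infty$ or $p=0$, and suppose that $X$ has almost scalar corners. Then
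$\cM_X$ is the largest proper ideal of $\cB(X)$, and $T\in\cB(X)$ is a commutator if
and only if $T-\lambda I\notin\cM_X$ for all $\lambda\ne0$.
\end{theorem}

\begin{proof}
The first assertion follows by a standard argument (see \cite{DJ10,AHK26}). If
$QJ=I$ and $\|QSJ-\lambda I\|<1/2$, then $QSJ$ or $Q(I-S)J$ is invertible, because
$|\lambda|\ge1/2$ or $|1-\lambda|\ge1/2$. Thus $S$ and $I-S$ never both belong to
$\cM_X$. If $U(S_1+S_2)V=I$, we apply this to $S=US_1V$ and see that $S_1$ or $S_2$
is outside $\cM_X$. So $\cM_X$ is closed under addition.

In view of Proposition \ref{necessary} and Corollary \ref{large}, it remains to
show that every $T\in\cM_X$ is a commutator. If $S\in\cM_X$ and
$\|QSJ-\lambda I\|<\e$, then $|\lambda|<\e$, since $QSJ$ is not invertible. Therefore,
for every $S\in\cM_X$ and $\e>0$, there are $Q,J\in\cB(X)$ with
\begin{equation}\label{small}
QJ=I,\qquad\|Q\|,\|J\|\le1+\e,\qquad\|QSJ\|\le\e .
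\end{equation}

Using the isometry between $X$ and $Y=(\sum X)_p$, define the following operators on
$X$. The operator $U_k$ puts a vector in the $k$-th place, $U_k'$ takes the $k$-th
coordinate, and $V_k$ and $V_k'$ are the shifts by $k+1$ places to the right and to
the left. Note that $U_k'x\to0$ for every $x$. Fix a dense sequence
$x_0,x_1,\dots$ in $X$.

Starting with $T_0=T$, we construct operators $T_n\in\cM_X$ and $G_n,H_n\in\cB(X)$.
Given $T_n$ and $H_0,\dots,H_{n-1}$, choose $k_n$ so that
\begin{equation}\label{far}
\|U_{k_n}'H_{n-1}\cdots H_0x_i\|\le2^{-n}\qquad(i\le n).
\end{equation}
Here and below, an empty product is $I$. Apply \eqref{small} to
$S=V_{k_n}'T_nV_{k_n}$ and $\e=2^{-n}$, and put
$$G_n=V_{k_n}J,\qquad H_n=QV_{k_n}',\qquad T_{n+1}=H_nT_nG_n .$$
Then $\|T_{n+1}\|\le2^{-n}$ and
\begin{equation}\label{relations}
H_nG_n=U_{k_n}'U_{k_n}=I,\qquad H_nU_{k_n}=U_{k_n}'G_n=0 .
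\end{equation}
If pairs are given the $\ell_p$-norm (the maximum norm for $p=0$), we also have
\begin{equation}\label{pairs}
\begin{split}
\|U_{k_n}x+G_ny\|&\le(1+2^{-n})\|(x,y)\|,\\
\|(U_{k_n}'x,H_nx)\|&\le(1+2^{-n})\|x\| .
\end{split}
\end{equation}

For finitely supported $y\in Y$ and for $x\in X$, set
$$J_ny=\sum_{m\ge n}G_n\cdots G_{m-1}U_{k_m}y_m,$$
$$(Q_nx)_m=U_{k_m}'H_{m-1}\cdots H_nx\quad(m\ge n),\qquad (Q_nx)_m=0\quad(m<n).$$
Let $c=\prod_{m\ge0}(1+2^{-m})$. Since $J_ny=U_{k_n}y_n+G_nJ_{n+1}y$, repeated use of
the first inequality in \eqref{pairs} shows that $J_n$ extends to an operator from
$Y$ to $X$ of norm at most $c$. The sequence $Q_nx$ has $U_{k_n}'x$ in the place $n$
and agrees with $Q_{n+1}H_nx$ after that place. So repeated use of the second
inequality shows that every finite section of $Q_nx$ has norm at most $c\|x\|$.
For $p\ge1$ this means that $Q_n:X\to Y$ has norm at most $c$. For $p=0$ it gives the
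same bound for $Q_n$ as a map into $(\sum X)_\infty$, and \eqref{far} then implies that
$Q_0$ takes its values in $Y$.

The relations \eqref{relations} give $Q_0J_0=I$. Moreover,
$J_0P_n=G_0\cdots G_{n-1}J_n$ and $P_nQ_0=Q_nH_{n-1}\cdots H_0$, whence
$$\|P_nQ_0TJ_0P_n\|=\|Q_nT_nJ_n\|\le c^2\|T_n\|\to0 .$$
By Theorem \ref{corner}, $T$ is a commutator.
\end{proof}

\section{Commutators on $C(K)$}

We shall represent $C(K)$ as a space of functions on a tree, a device familiar from
Bourgain's paper \cite{Bo79}. Two kinds of trees are needed. The tree $\cT_\infty$
consists of all non-empty finite sequences of positive integers. For
$\beta=\omega^\alpha$, where $\alpha\ge0$ is a countable ordinal, the tree $\cT_\beta$
consists of all non-empty finite sequences
$$s=\bigl((\gamma_1,n_1),\dots,(\gamma_k,n_k)\bigr),
\qquad\beta>\gamma_1>\dots>\gamma_k,$$
where the $\gamma_i$ are ordinals and the $n_i$ are positive integers. We call
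$\gamma_k$ the \emph{label} of $s$, and we give the empty sequence $\es$ the label
$\beta$.

Let $\cT$ be one of these trees. For $s,t\in\cT\cup\{\es\}$ we write $s\le t$ if $s$
is an initial segment of $t$, and $s\wedge t$ for the longest common initial segment.
Deleting the last term of $s\in\cT$ gives $s^-$, and $s$ is a \emph{child} of $s^-$.
The children of $\es$ are the \emph{roots}. In $\cT_\beta\cup\{\es\}$, a node with
label $\gamma$ has infinitely many children with each label $\delta<\gamma$.

The \emph{cone} of $s\in\cT$ is $\Gamma_s=\{t\in\cT:t\ge s\}$. Let $e_s$ be its
characteristic function, and let $E=E(\cT)$ be the closed linear span of these
functions in $\ell_\infty(\cT)$. With the convention $f(\es)=0$, the functionals
$$e_s^*(f)=f(s)-f(s^-)$$
are biorthogonal to the $e_s$ and have norm at most $2$. They separate the points of
$E$, as $f(t)=\sum_{s\le t}e_s^*(f)$. If $s_1,s_2,\dots$ are distinct children of one
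node, then $e_{s_i}^*\to0$ in the weak$^*$ topology. Also $e_{s_i}\to0$ weakly, since
these functions have disjoint supports.

\begin{lemma}\label{model}
For every infinite compact metric space $K$ there is a tree $\cT$ as above such that
$C(K)$ is isomorphic to $E(\cT)$. Moreover, $E(\cT)$ is isometric to
$(\sum E(\cT))_0$.
\end{lemma}

\begin{proof}
We use three classical theorems, for which we refer to \cite{Ro03}. The spaces $C(K)$
with $K$ uncountable and metrizable are mutually isomorphic (Milutin). If $K$ is
countably infinite, then $C(K)$ is isomorphic to $C[0,\omega^\beta]$ for some countable
$\beta=\omega^\alpha$ (Bessaga and Pe{\l}czy\'nski). A countable compact metric space
whose $\beta$-th derived set is a single point is homeomorphic to $[0,\omega^\beta]$
(Mazurkiewicz and Sierpi\'nski).

Let $K_\cT$ be the set of all downward closed chains in $\cT$, including the empty one.
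It is a closed subset of $\{0,1\}^\cT$. Identifying $t$ with $\{s\in\cT:s\le t\}$, we
regard $\cT$ as a dense subset of $K_\cT$, and the $e_s$ become the coordinate
functions. Their span is a self-adjoint algebra which separates points and whose only
common zero is $\es$. Hence $E(\cT)=\{f\in C(K_\cT):f(\es)=0\}$. This hyperplane is
isomorphic to $C(K_\cT)$, because $C(K_\cT)$ contains a complemented copy of $c_0$.

For $\cT=\cT_\infty$ the space $K_\cT$ is uncountable. For $\cT=\cT_\beta$ it equals
$\cT\cup\{\es\}$. Cones are open, and distinct children of a node converge to that
node. By induction, the $\gamma$-th derived set therefore consists of the nodes with
label at least $\gamma$, and the $\beta$-th one is $\{\es\}$. This proves the first
assertion. For the second, split the positive integers into infinitely many infinite
sets. Sorting the nodes by the first integer occurring in them divides $\cT$ into
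infinitely many mutually incomparable copies of itself.
\end{proof}

An \emph{embedding} is an injective map $\psi$ of $\cT\cup\{\es\}$ into itself such
that $\psi(\es)=\es$ and $\psi(s\wedge t)=\psi(s)\wedge\psi(t)$. It follows that
$s\le t$ if and only if $\psi(s)\le\psi(t)$.

We construct embeddings by the following recursion. List $\cT$ so that every node comes
after its predecessors, and put $\psi(\es)=\es$. On reaching $s$, select a child of
$\psi(s^-)$ that has not been selected before, and choose $\psi(s)$ in its cone. The
resulting map is strictly increasing. If $s$ and $t$ are incomparable, then $\psi(s)$
and $\psi(t)$ lie in the cones of different children of $\psi(s\wedge t)$. So $\psi$ is
an embedding.

\begin{lemma}\label{embedding}
For every embedding $\psi$, the formulas $J_\psi e_s=e_{\psi(s)}$ and
$Q_\psi f=f\circ\psi$ define contractions on $E$ with $Q_\psi J_\psi=I$.
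\end{lemma}

\begin{proof}
Let $u\in\cT$. The set $\{s\in\cT:\psi(s)\le u\}$ is a finite downward closed chain.
So, for $f$ in the span of the $e_s$, the number $(J_\psi f)(u)$ is either zero or the
value of $f$ at the last node of this chain. Hence $\|J_\psi\|\le1$.

The set $\{s\in\cT:\psi(s)\ge u\}$ is upward closed and closed under $\wedge$, so it is
empty or a cone. Thus $Q_\psi e_u\in E$, and $Q_\psi$ is a contraction on $E$. For
$u=\psi(s)$ this set is $\Gamma_s$, which gives $Q_\psi J_\psi e_s=e_s$.
\end{proof}

The next lemma is a tree version of the topological pigeonhole principle for
countable ordinals (see \cite{Ba86}). We prove it in the form that we need.

\begin{lemma}\label{colour}
If $\cT=F_1\cup\dots\cup F_m$, then $\psi(\cT)\subseteq F_i$ for some $i$ and some
embedding $\psi$.
\end{lemma}

\begin{proof}
First let $\cT=\cT_\infty$. Denote by $G_i$ the set of $t\in F_i$ such that $\Gamma_u$
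meets $F_i$ for all $u\ge t$. A cone that misses $G_i$ contains a cone that misses
$F_i$. If some cone missed all the $G_i$, then after $m$ steps we would reach a cone
missing all the $F_i$, which is absurd. So there is an $i$ such that $G_i$ meets the
cones of infinitely many roots. If $t\in G_i$, then $\Gamma_t\cap F_i\subseteq G_i$,
and hence $G_i$ meets the cone of every child of $t$. The recursion can therefore be
carried out with all values in $G_i$.

Now let $\cT=\cT_\beta$. Define, by induction on $\gamma$, the set $F_i^\gamma$ of all
$s\in F_i$ with the following property: for every $\delta<\gamma$, the set
$F_i^\delta$ meets the cones of infinitely many children of $s$. These sets decrease
as $\gamma$ grows, $F_i^0=F_i$, and every node of $F_i^\gamma$ has label at least
$\gamma$. Let $r_i(s)$ be the least $\gamma$ for which $F_i^\gamma$ misses $\Gamma_s$,
and let $r(s)$ be the natural (Hessenberg) sum of $r_1(s),\dots,r_m(s)$. Recall that
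the natural sum is strictly increasing in each variable, and that the ordinals below
$\beta=\omega^\alpha$ are closed under it.

We show by induction on the label $\gamma$ of $s\in\cT$ that $r(s)\ge\gamma$. Let
$\delta<\gamma$. Every sequence of ordinals has a non-decreasing subsequence, so there
are distinct children $c_1,c_2,\dots$ of $s$, all with label $\delta$, such that
$r_i(c_n)\ge r_i(c_1)$ for all $i$ and $n$. Choose $j$ with $s\in F_j$. Then
$s\in F_j^{r_j(c_1)}$, and so $r_j(s)>r_j(c_1)$. For every $i$ we have
$r_i(s)\ge r_i(c_1)$, because $\Gamma_{c_1}\subseteq\Gamma_s$. Hence
$r(s)>r(c_1)\ge\delta$. As $\delta<\gamma$ was arbitrary, $r(s)\ge\gamma$.

We claim that there is an $i$ such that, for every $\delta<\beta$, the set
$F_i^\delta$ meets the cones of infinitely many roots. For $\beta=1$ this is the usual
pigeonhole principle. Suppose that it fails for some $\beta>1$. Then there are
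$\delta_1,\dots,\delta_m<\beta$ such that all but finitely many roots $c$ satisfy
$r_i(c)\le\delta_i$ for all $i$. If $\delta$ is the natural sum of the $\delta_i$, then
$r(c)\le\delta$ for these roots. But $\delta+1<\beta$, and the infinitely many roots
with label $\delta+1$ satisfy $r(c)\ge\delta+1$. This contradiction proves the claim.

For this $i$ we carry out the recursion, choosing $\psi(s)\in F_i^\delta$ whenever $s$
has label $\delta$. This is possible by the claim if $s$ is a root. Otherwise it is
possible because $\psi(s^-)\in F_i^\gamma$ for some $\gamma>\delta$.
\end{proof}

We can now shrink an arbitrary operator to an almost scalar one. Reductions of a
similar nature underlie the proofs that $C[0,\xi]$ is primary for countable infinite
$\xi$ \cite{AB77,Bi78}. For us it matters that $Q$ and $J$ are contractions, since
the reduction is to be iterated.

\begin{proposition}\label{scalar}
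If $1\le p<\infty$ or $p=0$, then $X=(\sum E(\cT))_p$ has almost scalar corners.
\end{proposition}

\begin{proof}
Let $T\in\cB(X)$ and $\e>0$. Denote by $e_{m,s}$ and $e_{m,s}^*$ the copies of $e_s$
and $e_s^*$ belonging to the $m$-th summand.

We first remove the off-diagonal entries. List all pairs $(m,s)$ as $(m_i,s_i)$,
$i\ge1$, so that $(m,s)$ comes before $(m,t)$ whenever $s<t$. We construct embeddings
$\varphi_0,\varphi_1,\dots$ simultaneously. At the $i$-th step we take for
$\varphi_{m_i}(s_i)$ a new child $t_i$ of $\varphi_{m_i}(s_i^-)$, which in the case of
$\cT_\beta$ has the same label as $s_i$. There are infinitely many candidates. The
corresponding vectors are weakly null and the corresponding functionals are weak$^*$
null. So we can arrange that the numbers $a_{ij}=e_{m_i,t_i}^*(Te_{m_j,t_j})$ satisfy
$$|a_{ij}|+|a_{ji}|\le2^{-i-j}\e\qquad(j<i).$$
Put $J'=\bigoplus_mJ_{\varphi_m}$ and $Q'=\bigoplus_mQ_{\varphi_m}$. Since
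$\varphi_m(s^-)=\varphi_m(s)^-$, we have $e_s^*Q_{\varphi_m}=e_{\varphi_m(s)}^*$, and
so $(a_{ij})$ is the matrix of $Q'TJ'$. The operator
$$Nx=\sum_{i\ne j}a_{ij}\,e_{m_j,s_j}^*(x)\,e_{m_i,s_i}$$
has norm at most $\e$, and $Q'TJ'-N$ maps each $e_{m,s}$ to a multiple of itself. Thus
$Q'TJ'-N=\bigoplus_mD_m$, where the $D_m$ are uniformly bounded operators on $E$,
diagonal with respect to $(e_s)$.

Next consider any diagonal operator $D$ on $E$, say $De_s=d_se_s$. If
$u_1<\dots<u_k=t$ are all the non-empty initial segments of $t$, then summation by
parts gives
$$(Df)(t)=d_tf(t)+\sum_{i<k}(d_{u_i}-d_{u_{i+1}})f(u_i).$$
Any $k$ numbers in the closed unit disc occur as $f(u_1),\dots,f(u_k)$ for some $f$ of
norm at most one in the span of $e_{u_1},\dots,e_{u_k}$. Therefore
\begin{equation}\label{variation}
\|D\|=\sup_{t\in\cT}\bigl(|d_t|+v(t)\bigr),\qquad\text{where }\
v(t)=\sum_{i<k}|d_{u_i}-d_{u_{i+1}}| .
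\end{equation}
In particular, the functions $t\mapsto d_t$ and $v$ are bounded. Divide $\cT$ into
finitely many sets on each of which both functions oscillate by at most $\e$. By Lemma
\ref{colour}, some embedding $\psi$ maps $\cT$ into one of these sets. The operator
$Q_\psi DJ_\psi$ is diagonal with entries $d_{\psi(s)}$. Let $\mu$ be one of them. Then
$|d_{\psi(s)}-\mu|\le\e$ for all $s\in\cT$, and for every chain $u_1<\dots<u_k$ in $\cT$
we have
$$\sum_{i<k}|d_{\psi(u_i)}-d_{\psi(u_{i+1})}|\le v(\psi(u_k))-v(\psi(u_1))\le\e .$$
Applying \eqref{variation} to $Q_\psi DJ_\psi-\mu I$, we get
$\|Q_\psi DJ_\psi-\mu I\|\le2\e$.

Doing this for every $D_m$, we obtain embeddings $\psi_m$ and a bounded sequence of
scalars $\mu_m$. Choose $\lambda$ such that $|\mu_m-\lambda|\le\e$ for all $m$ in an
infinite set $\Lambda$. Let $J''$ be the natural isometry of $X$ onto the sum of the
summands indexed by $\Lambda$, and let $Q''$ be its natural contractive left inverse.
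The contractions
$$J=J'\Bigl(\bigoplus_mJ_{\psi_m}\Bigr)J'',\qquad
Q=Q''\Bigl(\bigoplus_mQ_{\psi_m}\Bigr)Q'$$
satisfy $QJ=I$ and $\|QTJ-\lambda I\|\le4\e$. As $\e$ was arbitrary, we are done.
\end{proof}

We have arrived at the main result.

\begin{theorem}\label{main}
Let $K$ be an infinite compact metric space, and let $X=C(K)$ or $X=\ell_p(C(K))$ with
$1\le p<\infty$. Then $\cM_X$ is the largest proper ideal of $\cB(X)$, and an operator
on $X$ is a commutator if and only if it is not of the form $\lambda I+S$ with
$\lambda\ne0$ and $S\in\cM_X$.
\end{theorem}

\begin{proof}
The assertion is invariant under isomorphisms. By Lemma \ref{model} we may assume that
$X=(\sum E(\cT))_p$, where $p=0$ in the case of $C(K)$. This space is separable and
isometric to $(\sum X)_p$, and it has almost scalar corners by Proposition
\ref{scalar}. So Theorem \ref{general} applies.
\end{proof}

The new part of Theorem \ref{main} is the description of the commutators. For earlier
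work on the question when $\cM_X$ is an ideal, see \cite{DJ10,KL12,AK26}. Known
descriptions of $\cM_{C(K)}$ turn the theorem into the following test.

\begin{corollary}\label{test}
Let $K$ be an infinite compact metric space. For an operator $T$ on $C(K)$, conditions
{\rm(a)} and {\rm(b)} below are equivalent. If $K$ is uncountable, for example if
$K=[0,1]$, they are also equivalent to {\rm(c)}.
\begin{enumerate}
\item[(a)] $T$ is a commutator.
\item[(b)] For every $\lambda\ne0$, the operator $T-\lambda I$ is bounded below on some
subspace isomorphic to $C(K)$.
\item[(c)] For every $\lambda\ne0$, the range of $(T-\lambda I)^*$ is not separable.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $S$ be an operator on $C(K)$. If $USV=I$, then $S$ is bounded below on the range of
$V$, which is a copy of $C(K)$. Conversely, suppose that $S$ is bounded below on a copy
$Z$ of $C(K)$. By a theorem of Pe{\l}czy\'nski \cite{Pe68}, every copy of $C(K)$ in a
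separable Banach space contains a further copy that is complemented in the whole space.
Applying this to $S(Z)$, we see that $S\notin\cM_{C(K)}$. So (a) and (b) are equivalent
by Theorem \ref{main}.

Let $K$ be uncountable. If $USV=I$, then $S^*$ has non-separable range, because
$C(K)^*$ is not separable. Conversely, Rosenthal \cite{Ro72} proved that an operator on
$C(K)$ whose adjoint has non-separable range is bounded below on a copy of $C[0,1]$.
By Milutin's theorem this is a copy of $C(K)$. Hence (b) and (c) are equivalent.
\end{proof}

For countable $K$, the members of the largest ideal can be far from small. Alspach
\cite{Al97} constructed a surjective operator $S$ on $C[0,\omega^{\omega^2}]$ that is not
bounded below on any copy of this space. By the open mapping theorem, $\|PS\|$ stays
away from zero as $P$ runs over the non-zero projections. So no operator matrix of $S$
has small rows. Nevertheless $S$ has small corners, and it is a commutator.

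Theorem \ref{general} applies to other spaces as well. Here is one more example.

\begin{corollary}\label{bochner}
Let $X=L_1([0,1];L_q[0,1])$, where $1<q<\infty$. An operator $T\in\cB(X)$ is a
commutator if and only if $T-\lambda I\notin\cM_X$ for all $\lambda\ne0$.
\end{corollary}

\begin{proof}
The space $X$ is separable and isometric to $(\sum X)_1$. Lechner, Motakis, M\"uller and
Schlumprecht \cite{LMMS22} proved that it is primary by showing that every
$T\in\cB(X)$ is, with arbitrarily small error, a $1$-projectional factor of a scalar
operator. Thus for every $\e>0$ there are $Q,J\in\cB(X)$ and a scalar $\lambda$ with
$QJ=I$, $\|Q\|\|J\|\le1+\e$ and $\|QTJ-\lambda I\|<\e$. After rescaling $Q$ and $J$,
this says that $X$ has almost scalar corners.
\end{proof}

\section{Commutators with a common factor}

Common quasi-nilpotent factors of finitely many operators were studied in
\cite[Section 3]{DMN06}. The corresponding question for commutators is whether given
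operators $T_i$ can be written as $[A,B_i]$ with a single $A$. Since the shift in Lemma
\ref{shift} does not depend on the operator, the answer is positive for any sequence in
the largest ideal.

\begin{theorem}\label{common}
Let $X$ be isomorphic to a space satisfying the hypotheses of Theorem \ref{general}, for
instance $X=C(K)$ with $K$ an infinite compact metric space. For any
$T_1,T_2,\ldots\in\cM_X$ there are $A,B_1,B_2,\ldots\in\cB(X)$ such that
$$T_i=AB_i-B_iA,\qquad i=1,2,\dots.$$
\end{theorem}

\begin{proof}
We may assume that $X$ itself satisfies these hypotheses. First note that
\eqref{small} can be achieved for finitely many $S_1,\dots,S_r\in\cM_X$ with one pair
$Q,J$. Indeed, apply \eqref{small} with $\eta$ in place of $\e$ to $S_1$, then to the
resulting corner of $S_2$, and so on. The composed operators satisfy $QJ=I$,
$\|Q\|,\|J\|\le(1+\eta)^r$ and $\|QS_iJ\|\le\eta(1+\eta)^{2r}$ for $i\le r$. It suffices
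to take $\eta$ small.

At the $n$-th step of the construction in the proof of Theorem \ref{general}, apply this
observation to the operators
$$V_{k_n}'H_{n-1}\cdots H_0\,T_i\,G_0\cdots G_{n-1}V_{k_n},\qquad 1\le i\le n+1 .$$
We obtain a single pair $Q_0,J_0$ with $Q_0J_0=I$ such that
$\|P_nQ_0T_iJ_0P_n\|\to0$ as $n\to\infty$, for every $i$.

In the proof of Theorem \ref{corner} we can now choose the $n$-th index so that the
bound $4^{-n}$ holds for all of $T_1,\dots,T_n$. This gives one isomorphism $W$ of
$(\sum X)_p$ onto $X$ with $\|P_nW^{-1}T_iWP_n\|\le4^{-n}$ whenever $n\ge i$. If $A_0$ is
the shift from Lemma \ref{shift}, then $W^{-1}T_iW=[A_0,C_i]$ for some operators $C_i$.
The operators $A=WA_0W^{-1}$ and $B_i=WC_iW^{-1}$ have the required property.
\end{proof}

\end{document}
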